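\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amscd,fullpage,hyperref}

\title{A short construction of $p$-adic Hecke $L$-functions for totally imaginary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
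\newcommand{\cO}{\mathcal{O}}
\newcommand{\OCp}{\mathcal{O}_{\mathbb{C}_p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frf}{\mathfrak{f}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\one}{\underline{1}}
\newcommand{\uk}{\underline{k}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Local}{Local}

\begin{document}

\begin{abstract}
Kings and Sprang have interpolated critical Hecke $L$-values of a totally
imaginary field by a rigid analytic function, at every unramified prime $p$,
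ordinary or not. We give a short proof of their theorem, which covers ramified
primes as well. The $p$-adic Fourier isomorphisms of the original proof are
replaced by the chain rule for multiplication by $p^n$ on a formal group. The
theory of Eisenstein--Kronecker classes on the Poincar\'e bundle is replaced by
one theta integral, whose singularities are Bochner--Martinelli kernels.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Since Kubota and Leopoldt, the construction of a $p$-adic $L$-function has had
two steps. One shows that suitably normalized special values are algebraic, and
one proves congruences between them. For Hecke characters of a totally
imaginary field, both steps take place on an abelian variety with complex
multiplication, and the second is sensitive to its reduction at $p$.

If the reduction is ordinary, the values are the moments of a measure. This is
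due to Katz \cite{Ka78} for CM fields and to Kings and Sprang \cite{KS25} in
general. At the other primes the known results, among them those of Katz
\cite{Ka77}, Boxall \cite{Bo} and Schneider--Teitelbaum \cite{ST}, were long
confined to imaginary quadratic fields. Kings and Sprang removed this
restriction in \cite[Theorem 10.1]{KS26}, where they prove the following for
$p$ unramified in $L$.

\begin{maintheorem}[see Theorem \ref{thm:main}]
Let $L$ be a totally imaginary field, $\Sigma$ a CM type induced from a CM
subfield, $p$ a prime and $\frf\neq\cO_L$ an ideal prime to $p$. The variety of
$\Sigma$-analytic characters of $\Gal(L(p^\infty\frf)/L)$ carries a rigid
analytic function $L_p$ such that
\[
 \frac{L_p(\chi)}{\Omega_p^\alpha}
 =(\alpha-\one)!\,\Local(\chi,\Sigma)
 \prod_{\frp\mid p}\Bigl(1-\frac{\chi(\frp^{-1})}{N\frp}\Bigr)
 \frac{L_\frf(\chi,0)}{\Omega^\alpha}
\]
whenever $\chi$ is an algebraic Hecke character with conductor dividing
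$p^\infty\frf$ and infinity type $-\alpha\in\Z^\Sigma$, $\alpha\geq\one$.
\end{maintheorem}

Here $\Omega$ and $\Omega_p$ are periods of an abelian scheme $\cA$ with
$\cA(\C)=\C^\Sigma/\cO_L$. Remark \ref{rem:periods} compares the normalization
of $\Omega_p$ with the one printed in \cite{KS26}.

The original proof combines two theories. The first, developed in \cite{KS26}
and in a related form by Graham, van Hoften and Howe \cite{GHH}, identifies
distributions with functions on character varieties, and character varieties
with generic fibers of $p$-divisible groups. In \cite{KS26} it rests on Amice's
theorem, on coherent sheaves on rigid Stein spaces and on the classification of
Scholze--Weinstein \cite{SW}. The second is the theory of
Eisenstein--Kronecker classes \cite{KS25}. These are constructed from the
cohomology of the completed Poincar\'e bundle and computed with polylogarithmic
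currents.

In this paper we prove Theorem A without using results from either theory. Two
statements with short proofs take their place. The first supplies the
congruences.

\begin{maintheorem}[see Theorem \ref{thm:moments}]
The derivatives at torsion points of an integral function on $\cA[p^\infty]$
are the moments of a locally $\Sigma$-analytic distribution on
$\cO_L\otimes\Z_p$.
\end{maintheorem}

The reason is that the moments on a coset modulo $p^n$ are derivatives of a
function which factors through $[p^n]$. Each derivative then contributes a
factor $p^n$. The second statement supplies the function.

\begin{maintheorem}[see Theorem \ref{thm:generating}]
On each residue disc of $\cA\smallsetminus\cA[p]$ one can choose a rational
function, with one bound on all denominators, so that the partial Hecke
$L$-values occurring in Theorem A are explicit finite sums of derivatives of
these functions at torsion points, multiplied by $\Omega^\alpha$.
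\end{maintheorem}

To prove this we write down a closed differential form $\eta$, invariant under
a group $\Gamma$ of units, whose periods are Hecke's integrals for the
$L$-values. Its residues are algebraic up to a period, so by GAGA the same holds
for its class, apart from a constant. Three observations keep the argument
short. First, the constant need not be determined: it corresponds to a Dirac
distribution at $0$, and we integrate only over $(\cO_L\otimes\Z_p)^\times$.
For this reason the Poincar\'e bundle is not needed. Second, the class lies in
the top degree for $\Gamma$, where group cohomology is the module of
coinvariants, so its germs are represented by functions. Third, the poles may be
placed on $\cA[p]$, which again has no effect on
$(\cO_L\otimes\Z_p)^\times$. Thus no auxiliary ideal has to be introduced and
later removed. One class on one abelian scheme serves for all $\frf$ and all ray
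classes.

Apart from the theory of complex multiplication and class field theory, which
are needed to state Theorem A, we use standard sheaf cohomology
\cite{Gr,Se}, two facts on local residues \cite{GH}, and three facts from
Tate's article \cite{Ta}. They are stated where they are needed. We do not
reprove the Fourier isomorphisms of \cite{KS26}, which are of independent
interest.

Several of the ideas have earlier sources. To define a distribution by its
moments on cosets, through the first equalities in \eqref{eq:moment}, is the
method of Bannai and Kobayashi \cite{BK} for Lubin--Tate groups. They obtain
much finer bounds than ours; the crude bound has the advantage that its proof
works in any dimension. To prove algebraicity by means of an equivariant
coherent class with prescribed residues is the central idea of \cite{KS25}, and
our class is a simplified relative of the one studied there and in \cite{Du}.
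The passage from a Gaussian form to an Eisenstein class, by summing over a
lattice and integrating along a ray, follows Bergeron, Charollois and Garc\'ia
\cite{BCG}. The formula for $L_p$ as an integral over the local units is
modeled on \cite{KS26}, and the final computation of Euler factors is the usual
one from Tate's thesis and \cite{Ka78}. Finally, Liu \cite{Liu} has recently
applied the classes of \cite{KS25} to Rankin--Selberg $L$-values of finitely
many infinity types, using an integral trace estimate which also allows
ramified primes.

\part{Distributions on Tate modules}

We attach a locally analytic distribution to every integral function on a
$p$-divisible group.

\section{$p$-divisible groups and analytic functions}\label{sec:pdiv}

Normalize the absolute value of $\Cp$ by $|p|=p^{-1}$. Let $G$ be a
$p$-divisible group over $\OCp$ of dimension $d$ and height $h$, which is
defined over the integers of a finite extension of $\Q_p$. Put
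$G_\tors:=\bigcup_nG[p^n](\OCp)$. The formal group of $G$ is $G^0=\Spf B$,
where $B$ is a power series ring over $\OCp$ in $d$ variables. For
$u\in G^0_\tors$ let $\tau_u\colon B\to B$ be the translation by $u$. We view a
basis $\delta_1,\dots,\delta_d$ of $W:=\Lie(G)\otimes\Cp$ as a set of invariant
derivations of $B[1/p]$. The following facts are found in
\cite[\S\S2.2, 2.3 and 4.1]{Ta}.

\begin{enumerate}
\item[(T1)] The map $[p^n]\colon G^0\to G^0$ is finite and faithfully flat,
with kernel $G^0[p^n]$.
\item[(T2)] The module $T:=T_pG^\vee=\Hom(G,\mu_{p^\infty})$ is free of rank
$h$ over $\Z_p$, and evaluation $\langle a,t\rangle$ makes it the Pontryagin
dual of $G_\tors$. Each $a\in T$ induces a homomorphism
$\Psi_a\colon G^0\to\widehat{\mathbb{G}}_m$. As an element of $B^\times$ it
satisfies
\[
 \Psi_a(0)=1,\qquad \tau_u\Psi_a=\langle a,u\rangle\Psi_a,\qquad
 \delta_j\Psi_a=a_j\Psi_a,
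\]
where $a\mapsto a_j$ is a $\Z_p$-linear map $T\to\Cp$.
\item[(T3)] These $d$ linear maps are linearly independent over $\Cp$. In other
words, the Hodge--Tate map $W\to\Hom(T,\Cp)$ is injective.
\end{enumerate}

The scheme $G^0[p^n]$ is flat with \'etale generic fiber, so its
$\OCp$-points are schematically dense. Hence (T1) and descent give, for
$g\in B$,
\begin{equation}\label{eq:descent}
 \tau_ug=g\ \text{ for all }u\in G^0[p^n](\OCp)
 \quad\Longrightarrow\quad g\in[p^n]^*B .
\end{equation}

We scale the $\delta_j$ so that $|z_j|\leq1$ for all $z\in T$, and we write
$z^i:=\prod_jz_j^{i_j}$ and $|i|:=\sum_j i_j$ for $i\in\N^d$.

\begin{definition}
Let $S$ be a Banach space over $\Cp$. We denote by $C_m(S)$ the space of
functions $H\colon T\to S$ which have on every coset $a+p^mT$ an expansion
\begin{equation}\label{eq:expansion}
 H(z)=\sum_{i\in\N^d}c_{a,i}\Bigl(\frac{z-a}{p^m}\Bigr)^i,
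 \qquad c_{a,i}\in S,\quad c_{a,i}\to0 .
\end{equation}
We put $\|H\|_m:=\max_{a,i}\|c_{a,i}\|$ and
$C_W^\an(T,S):=\bigcup_mC_m(S)$.
\end{definition}

By (T3) and the identity theorem on $\Z_p^h$, the coefficients are determined
by $H$ and $a$. Moving $a$ within its coset translates the variables by
elements of $\OCp$, which does not change the norm. Thus $C_m(S)$ is a Banach
space, in which the functions with finite expansions are dense. The inclusions
$C_m(S)\subset C_{m+1}(S)$ are continuous.

For a locally constant function $\rho$ on $T$ we put
\[
 \widehat\rho(t):=\int_T\rho(z)\langle z,t\rangle^{-1}\,\dd z,
 \qquad\text{so that}\qquad
 \rho(z)=\sum_{t\in G_\tors}\widehat\rho(t)\langle z,t\rangle .
\]
The integral is the mean value, and $\widehat\rho$ has finite support.

\section{The moment estimate}

\begin{definition}
An \emph{integral function} on $G$ is a family $F=(F_t)_{t\in G_\tors}$ in $B$
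such that $F_{t+u}=\tau_uF_t$ for all $u\in G^0_\tors$. One should think of
$F_t$ as the Taylor series of $F$ at $t$.
\end{definition}

\begin{theorem}\label{thm:moments}
Let $F$ be an integral function on $G$. There is a unique linear form $\mu_F$
on $C^\an_W(T,\Cp)$, continuous on each $C_m(\Cp)$, such that
\begin{equation}\label{eq:integration}
 \int_T\rho(z)z^i\,\dd\mu_F=\sum_{t\in G_\tors}\widehat\rho(t)\,(\delta^iF_t)(0)
\end{equation}
for all locally constant $\rho$ and all $i\in\N^d$.
\end{theorem}

\begin{proof}
The functions $\langle z,t\rangle z^i$ form a basis of the space of locally
polynomial functions in $z_1,\dots,z_d$. So \eqref{eq:integration} defines
$\mu_F$ on this space, and we have to bound it for each norm $\|\cdot\|_m$.

For $a\in T$ and $n\geq0$ consider
\[
 g:=\Psi_a^{-1}\sum_{t\in G[p^n](\OCp)}\langle a,t\rangle^{-1}F_t\in B .
\]
Translation by $u\in G^0[p^n](\OCp)$ multiplies both $\Psi_a$ and the sum by
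$\langle a,u\rangle$. By \eqref{eq:descent} we have $g=[p^n]^*g'$ with
$g'\in B$. The characteristic function of $a+p^nT$ is
$p^{-hn}\sum_{p^nt=0}\langle z-a,t\rangle$. Using the operator identities
$(\delta_j-a_j)\Psi_a=\Psi_a\delta_j$ and
$\delta_j[p^n]^*=p^n[p^n]^*\delta_j$, we get
\begin{equation}\label{eq:moment}
 p^{hn}\int_{a+p^nT}(z-a)^i\,\dd\mu_F
 =\bigl((\delta-a)^i(\Psi_ag)\bigr)(0)
 =(\delta^ig)(0)
 =p^{n|i|}(\delta^ig')(0).
\end{equation}
Choose $m_0\geq0$ with $p^{m_0}\delta_jB\subset B$ for all $j$, and take
$n=m+m_0$. Then \eqref{eq:moment} gives
\[
 \Bigl|\int_{a+p^nT}\Bigl(\frac{z-a}{p^m}\Bigr)^i\dd\mu_F\Bigr|\leq p^{hn}
 \qquad\text{for all $a$ and $i$.}
\]
Now let $H\in C_m(\Cp)$ be locally polynomial. Cut $T$ into cosets $a+p^nT$ and
use on each of them the expansion \eqref{eq:expansion} centered at $a$. The
ultrametric inequality yields $|\mu_F(H)|\leq p^{hn}\|H\|_m$. So $\mu_F$
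extends uniquely to $C_m(\Cp)$, and by density the extensions for different $m$
agree.
\end{proof}

Since $C_m(S)=C_m(\Cp)\widehat\otimes S$, termwise integration of
\eqref{eq:expansion} defines $\int_TH\,\dd\mu_F\in S$ for every
$H\in C^\an_W(T,S)$. This integral commutes with continuous linear maps
$S\to S'$. By linearity, everything extends to families $F$ which become
integral after multiplication by a power of $p$.

\part{Interpolation of Hecke $L$-values}

After stating the main result, we construct an algebraic generating function
for the $L$-values and apply Theorem \ref{thm:moments} to it.

\section{Hecke characters and periods}

Fix a prime $p$ and embeddings of $\Qbar$ into $\C$ and $\Cp$. Let $L$ be a
totally imaginary field of degree $2d$, and let
$\Sigma=\{\sigma_1,\dots,\sigma_d\}$ be a CM type induced from a CM type
$\Sigma_0$ of a CM subfield $K$. Let $\frf\neq\cO_L$ be an integral ideal prime
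to $p$.

\begin{notation}
We put $\cO_p:=\cO_L\otimes\Z_p$. For $\lambda$ in $L$ or $\cO_p$ we write
$\lambda_j:=\sigma_j(\lambda)$. We use multi-index notation for powers and
factorials, and $\uk:=(k,\dots,k)$. Congruences modulo $\frf$ are
multiplicative, and $\cO_\frf^\times$ is the group of units $\equiv1\bmod\frf$.
\end{notation}

Let $\chi$ be an algebraic Hecke character with conductor dividing
$p^\infty\frf$ and infinity type $-\alpha\in\Z^\Sigma$, where $\alpha\geq\one$.
Such a character is critical. Let $\chi_p=\prod_{\frp\mid p}\chi_\frp$ be the
component at $p$ of the corresponding idele class character. If $(\lambda)'$
denotes the prime-to-$p$ part of the ideal $(\lambda)$, then
\begin{equation}\label{eq:product}
 \chi((\lambda)')\,\chi_p(\lambda)=\lambda^{-\alpha}
 \qquad\text{for }\lambda\equiv1\bmod\frf .
\end{equation}
We set $\chi(\frp^{\pm1}):=0$ if $\chi$ is ramified at $\frp$, and
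$L_\frf(\chi,s):=\sum_{(\fra,\frf)=1}\chi(\fra)N\fra^{-s}$.

Let $\cG:=\Gal(L(p^\infty\frf)/L)$ and let $[\fra]\in\cG$ be the Artin symbol.
There is a continuous homomorphism $\rec\colon\cO_p^\times\to\cG$ with
$\rec(\lambda)=[(\lambda)]^{-1}$ for all $\lambda\equiv1\bmod\frf$ prime to
$p$. We regard $\chi$ as the continuous character $\cG\to\Cp^\times$ with
$[\fra]\mapsto\chi(\fra)$. By \eqref{eq:product},
\begin{equation}\label{eq:avatar}
 \chi(\rec z)=\chi_p(z)z^\alpha\qquad\text{for }z\in\cO_p^\times .
\end{equation}

The character variety $\widehat\cG$ is the rigid space over $\Cp$ whose points
in an affinoid algebra $S$ are the continuous characters
$\kappa\colon\cG\to S^\times$. Near $0\in\cO_p$ the map
$\log\circ\,\kappa\circ\rec\circ\exp$ is $\Z_p$-linear. Hence there are unique
$s_\sigma\in S$, indexed by all embeddings of $L$, with
\begin{equation}\label{eq:weights}
 \kappa(\rec z)=\exp\Bigl(\sum_\sigma s_\sigma\log\sigma(z)\Bigr)
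 \qquad\text{for $z$ near $1$.}
\end{equation}

\begin{definition}
The \emph{$\Sigma$-analytic character variety} $\widehat\cG_{W(\Sigma)}$ is the
closed subspace of $\widehat\cG$ on which $s_\sigma=0$ for all
$\sigma\notin\Sigma$.
\end{definition}

This spells out the definition in \cite[\S5]{KS26}. By \eqref{eq:avatar}, the
character $\chi$ is a point of $\widehat\cG_{W(\Sigma)}$.

Let $R:=\Qbar\cap\OCp$. By the theory of complex multiplication, the torus
$X:=\C^\Sigma/\cO_L$ is the set of complex points of an abelian scheme $\cA$
over $R$ with an action of $\cO_L$. Let $A$ be its generic fiber. We identify
$L/\cO_L$ with the torsion subgroup of $\cA(R)=A(\Qbar)$. Choose a basis
$\omega_1,\dots,\omega_d$ of the invariant differentials on $A$ with
$[a]^*\omega_j=a_j\omega_j$ for $a\in\cO_L$.

We apply Section \ref{sec:pdiv} to $G:=\cA[p^\infty]$, for which
$G_\tors=\cO_p[1/p]/\cO_p$. The Pontryagin dual $T$ is free of rank one over
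$\cO_p$. Fix any generator $\psi$ and use it to identify $T$ with $\cO_p$. Then
$\langle z,t\rangle=\psi(zt)$, and $\psi$ is non-trivial on each
$\frp^{-1}\cO_p/\cO_p$.

\begin{definition}
Let $v_1,\dots,v_d$ be the coordinates of $\C^\Sigma$. The periods
$\Omega=(\Omega_j)_j$ and $\Omega_p=(\Omega_{p,j})_j$ are defined by
\[
 \omega_j=\Omega_j\,\dd v_j,\qquad
 \dd\log\Psi_1=-\sum_j\Omega_{p,j}^{-1}\,\omega_j .
\]
\end{definition}

The coefficients of $\dd\log\Psi_1$ are indeed non-zero, by (T3) and
$\Psi_a=[a]^*\Psi_1$. We put
\[
 \partial_j:=-\Omega_j^{-1}\frac{\partial}{\partial v_j},\qquad
 \delta_j:=\Omega_{p,j}\,\partial_j .
\]
The vector fields $\partial_j$ are dual to the $-\omega_j$, hence defined over
$\Qbar$. We have $\delta_j\Psi_a=\sigma_j(a)\Psi_a$, so the two meanings of
$a_j$ agree.

\begin{remark}\label{rem:periods}
We normalize $\Omega_p$ in the manner of \cite{Ka78}, so that
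$\Omega_p^\alpha/\Omega^\alpha$ does not depend on the choice of the
$\omega_j$. In \cite[Definition 11.4]{KS26} the symbol $\Omega_p$ is assigned
to the value of the Hodge--Tate pairing, which is the reciprocal of our period
up to the sign convention for that pairing. The interpolation formula there has
to be read with the present normalization. This is also what
\cite[Theorem 15.2]{KS26} produces, since the polynomial function attached to
$\partial^\alpha$ is $\Omega_p^{-\alpha}z^\alpha$ in our notation. Choosing the
opposite sign for $\Omega_p$ amounts to replacing $\psi$ by $\psi^{-1}$ in the
Gauss sums below, as one sees on multiplying $L_p$ by
$\kappa\mapsto\kappa(\rec(-1))$.
\end{remark}

\section{The main result}

For $\frp\mid p$ let $\rho_\frp$ be the restriction of $\chi_\frp$ to
$\cO_{L,\frp}^\times$, extended by zero to $\cO_{L,\frp}$, and let
$\frp^{m_\frp}$ be the conductor of $\chi_\frp$. Write
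$\prod_{\frp\mid p}\frp^{m_\frp}=(c)\frn$ with $c\equiv1\bmod\frf$ and $\frn$
prime to $p\frf$. The local factor of \cite[Definition 16.4]{KS26} is the
normalized product of Gauss sums
\[
 \Local(\chi,\Sigma):=\frac{c^\alpha}{\chi(\frn)}
 \prod_{m_\frp>0}\widehat{\rho}_\frp(c^{-1}).
\]
By \eqref{eq:product} we have $c^\alpha/\chi(\frn)=\chi_p(c^{-1})$, and
$\chi_\frp(c)=1$ if $m_\frp=0$. Therefore
\begin{equation}\label{eq:local}
 \Local(\chi,\Sigma)=\prod_{m_\frp>0}(\chi_\frp\widehat{\rho}_\frp)(c^{-1}).
\end{equation}

\begin{theorem}\label{thm:main}
Let $p$ be any prime and $\frf\neq\cO_L$ an integral ideal prime to $p$. There
exists $L_p\in\cO(\widehat\cG_{W(\Sigma)})$ such that
\[
 \frac{L_p(\chi)}{\Omega_p^\alpha}
 =(\alpha-\one)!\,\Local(\chi,\Sigma)
 \prod_{\frp\mid p}\Bigl(1-\frac{\chi(\frp^{-1})}{N\frp}\Bigr)
 \frac{L_\frf(\chi,0)}{\Omega^\alpha}
\]
for all algebraic Hecke characters $\chi$ with conductor dividing
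$p^\infty\frf$ and infinity type $-\alpha\in\Z^\Sigma$, $\alpha\geq\one$. Both
sides lie in $\Qbar$.
\end{theorem}

The proof is completed in Section \ref{sec:proof}. We first fix a group of
units and note that only parallel infinity types occur.

\begin{lemma}\label{lem:units}
There is a subgroup $\Gamma\cong\Z^{d-1}$ of finite index in $\cO_\frf^\times$
with $\gamma^{\one}=1$ for all $\gamma\in\Gamma$. If $i\in\Z^d$ satisfies
$|\gamma^i|=1$ in $\C$ for all $\gamma\in\Gamma$, then $i\in\Z\one$. In
particular, for $\chi$ as in Theorem \ref{thm:main} one has $\alpha=\uk$ with
$k\geq1$, and $\chi_p(\Gamma)=1$.
\end{lemma}

\begin{proof}
We have $\gamma^{\one}=\prod_{\sigma\in\Sigma_0}\sigma(N_{L/K}\gamma)$. This
equals $1$ if $N_{L/K}\gamma$ is a totally positive unit of the maximal real
subfield of $K$, and such units have finite index in $\cO_K^\times$. This gives
$\Gamma$. By Dirichlet's unit theorem, the vectors $(\log|\gamma_j|)_j$ form a
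full lattice in the hyperplane of vectors with sum zero, which proves the
second claim. Finally, $\gamma^{-\alpha}=\chi_p(\gamma)$ is a root of unity by
\eqref{eq:product}.
\end{proof}

\section{The form $\eta$ and Eisenstein series}

Let $Z:=p^{-1}\cO_L/\cO_L\subset X$ and $X^\circ:=X\smallsetminus Z$. Define
$\epsilon\colon Z\to\Q$ by
\[
 \epsilon(0):=1-p^{-2d},\qquad \epsilon(u):=-p^{-2d}\quad(u\neq0),
\]
so that $\sum_u\epsilon(u)=0$. Let $P:=\R_{>0}^d$ and
$Y:=\{y\in P: y_1\cdots y_d=1\}$. We write $r\in P$ as $r=qy$ with $q>0$ and
$y\in Y$, and we orient $Y$ so that $P=\R_{>0}\times Y$ has its standard
orientation. The group $\Gamma$ acts on $\C^\Sigma\times P$ by
$(v_j,r_j)\mapsto(\gamma_jv_j,|\gamma_j|^{-2}r_j)$. It fixes $q$, and it acts
freely on $Y$ with quotient a compact torus.

All differential forms are smooth and are taken modulo
$\dd v_1,\dots,\dd v_d$. Thus they involve only the $\dd\bar v_j$ and
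$\dd r_j$, the differential is $\bar\partial+\dd_r$, and holomorphic functions
of $v$ are closed.

\begin{definition}
With $w_j:=r_j\bar v_j$ we put
\[
 \Phi(v,r):=e^{-\sum_jv_jw_j}\,\dd w_1\wedge\dots\wedge\dd w_d,\qquad
 \Theta(v,r):=\sum_{\lambda\in p^{-1}\cO_L}\epsilon(\lambda)\,\Phi(v-\lambda,r).
\]
\end{definition}

The form $\Phi$ is closed. It is $\Gamma$-invariant because $\gamma$ multiplies
$w_j$ by $\gamma_j^{-1}$ and $\gamma^{\one}=1$. So $\Theta$ is a closed
invariant $d$-form on $X\times P$. The coefficients of $\Phi$ are polynomials
times the Gaussian $e^{-\sum r_j|v_j|^2}$. The coefficients of $\Theta$ and all
their derivatives therefore satisfy locally uniform bounds, with some $b>0$,
\begin{equation}\label{eq:decay}
 O(e^{-bq})\ \text{ on $X^\circ\times Y$ as }q\to\infty,\qquad
 O(e^{-b/q})\ \text{ on $X\times Y$ as }q\to0 .
\end{equation}
The first bound is clear. The second is Poisson summation: in the Fourier
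expansion on $X$ the constant term is a multiple of $\sum_u\epsilon(u)=0$, and
the coefficient at a non-zero vector $\xi$ of the dual lattice is a polynomial
in $\xi,\bar\xi,r^{\pm1}$ times $e^{-\pi^2\sum|\xi_j|^2/r_j}$.

We can thus integrate along $q$ and obtain a $\Gamma$-invariant $(d-1)$-form
\[
 \eta:=\int_0^\infty(\iota_{\partial/\partial q}\Theta)\,\dd q
 \qquad\text{on }X^\circ\times Y .
\]
It is closed by Stokes' theorem, since \eqref{eq:decay} leaves no boundary
terms. For $d=1$ it is the elliptic function $\zeta(v)-p^{-1}\zeta(pv)$, where
$\zeta$ is the Weierstrass zeta function. In general its singularities are
given by the Bochner--Martinelli kernel
\[
 \beta(v):=\frac{(d-1)!}{\|v\|^{2d}}\sum_j(-1)^{j-1}\bar v_j\,
 \dd\bar v_1\wedge\dots\wedge\widehat{\dd\bar v_j}\wedge\dots\wedge\dd\bar v_d .
\]

\begin{lemma}\label{lem:singularity}
For $u\in Z$, the form $\eta|_{y=\one}-\epsilon(u)\beta(v-u)$ extends smoothly
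across $u$.
\end{lemma}

\begin{proof}
On $y=\one$ we have
$\Phi=e^{-q\|v\|^2}\bigwedge_j(q\,\dd\bar v_j+\bar v_j\,\dd q)$, whose integral
along $q$ is $\beta(v)$. Lift $u$ to $p^{-1}\cO_L$. The form
$\Theta-\epsilon(u)\Phi(v-u,r)$ and its derivatives are bounded as $q\to0$ and
decay exponentially as $q\to\infty$, uniformly in a full neighborhood of $u$.
So its integral is smooth there.
\end{proof}

\begin{definition}
A function $\phi\colon L/\cO_L\to\Qbar$ is \emph{admissible} if it is
$\Gamma$-invariant, has finite support, vanishes on the $p$-power torsion, and
satisfies $\sum_{u\in Z}\phi(x+u)=0$ for all $x$. For such $\phi$ and $k\geq1$
we put
\[
 E_k(\phi,s):=\sum_{\lambda\in L^\times/\Gamma}
 \frac{\phi(\lambda)}{\lambda^{\uk}\,N\lambda^s}\quad(\operatorname{Re}s>1),
 \qquad
 \ell_{\phi,k}(g):=\sum_x\phi(x)\,(\partial^{\uk-\one}g_x)(x).
\]
Here $g=(g_x)_x$ is a family of holomorphic germs along the support of $\phi$.
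\end{definition}

The linear form $\ell_{\phi,k}$ is $\Gamma$-invariant, because
$\partial_1\cdots\partial_d$ commutes with $\Gamma$. It kills constant
functions, because $\sum_x\phi(x)=0$. We also apply it to differential forms,
by differentiating the coefficients and pulling back to $\{x\}\times Y$ or
$\{x\}\times P$. This operation commutes with $\dd$ and with $\Gamma$.

\begin{proposition}\label{prop:hecke}
The function $E_k(\phi,s)$ extends to an entire function of $s$, and
\[
 \int_{Y/\Gamma}\ell_{\phi,k}(\eta)=(\uk-\one)!\;\Omega^{\one-\uk}E_k(\phi,0).
\]
\end{proposition}

\begin{proof}
We have $\partial_j\Phi=\Omega_j^{-1}w_j\Phi$, and admissibility gives
$\sum_u\epsilon(u)\phi(\lambda+u)=\phi(\lambda)$. Hence
\[
 \ell_{\phi,k}(\Theta)=\Omega^{\one-\uk}\sum_{\lambda\in L^\times}\phi(\lambda)
 \bigwedge_j(r_j\bar\lambda_j)^ke^{-r_j|\lambda_j|^2}\frac{\dd r_j}{r_j}.
\]
By \eqref{eq:decay}, the integral
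$I(s):=\int_{P/\Gamma}(r_1\cdots r_d)^s\,\ell_{\phi,k}(\Theta)$ is entire, and
$I(0)=\int_{Y/\Gamma}\ell_{\phi,k}(\eta)$. For $\operatorname{Re}s>1$ we unfold
it into a sum over $L^\times/\Gamma$ of integrals over $P$. Each of these is a
product of $d$ integrals for Euler's gamma function $\mathbf{\Gamma}$, and we
find $I(s)=\Omega^{\one-\uk}\,\mathbf{\Gamma}(k+s)^dE_k(\phi,s)$.
\end{proof}

\section{An algebraic generating function}

Let $\cU:=\cA\smallsetminus\cA[p]$, with generic fiber $U$. We write $\bar x$
for the reduction of $x\in\cA(R)$. Reduction is injective on torsion of order
prime to $p$. So $\bar x\in\cU(\Fbar)$ for every torsion point $x$ whose order
is not a power of $p$.

\begin{theorem}\label{thm:generating}
There are an integer $n_0$ and functions $f_Q\in p^{-n_0}\cO_{\cA,Q}$, one for
each $Q\in\cU(\Fbar)$, such that for all admissible $\phi$ and all $k\geq1$
\[
 \sum_x\phi(x)\,(\partial^{\uk-\one}f_{\bar x})(x)
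 =(\uk-\one)!\,\frac{E_k(\phi,0)}{\Omega^{\uk}} .
\]
In particular, the right hand side is algebraic.
\end{theorem}

We recall the standard tools used in the proof. For a ringed space $V$ with an
action of $\Gamma$, let $H^n_\Gamma(V)$ be the value at $\cO_V$ of the $n$-th
derived functor of $\cF\mapsto\cF(V)^\Gamma$ on equivariant abelian sheaves
\cite[Chapter V]{Gr}.

\begin{enumerate}
\item[(E1)] There is a functorial spectral sequence
$H^i(\Gamma,H^j(V,\cO))\Rightarrow H^{i+j}_\Gamma(V)$. The same holds with
supports in a $\Gamma$-stable closed subset, and one has the usual localization
sequence.
\item[(E2)] The cohomology of $\Gamma\cong\Z^{d-1}$ is computed by a finite
Koszul complex. So it commutes with flat extension of scalars, it vanishes on
non-trivial complex characters, and $H^{d-1}(\Gamma,M)$ is functorially the
module of coinvariants $M_\Gamma$. We fix the sign so that for $M=\C$ this
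identification is integration over $Y/\Gamma$.
\item[(E3)] For a $\Gamma$-stable subset $\Delta\subset V$, the functor
$\cF\mapsto\prod_{x\in\Delta}\cF_x$ is exact. So taking germs extends uniquely
to a morphism of $\delta$-functors, which in degree $d-1$ gives a map
\[
 H^{d-1}_\Gamma(V)\to\Bigl(\prod_{x\in\Delta}\cO_{V,x}\Bigr)_\Gamma,
 \qquad\theta\mapsto\theta|_\Delta .
\]
By uniqueness it is compatible with pullbacks, and with passing from the stalks
at points to the stalks at generizations of them.
\end{enumerate}

At a point $u$ of a smooth variety or a complex manifold of dimension $d$, the
local cohomology $H^j_u(\cO)$ vanishes for $j<d$. Local parameters
$\pi_1,\dots,\pi_d$ define a \v{C}ech class
$[1/\pi_1\cdots\pi_d]\in H^d_u(\cO)$. We need two facts about these classes,
for which see \cite[Chapter 5, \S1]{GH}.

\begin{enumerate}
\item[(R1)] A change of parameters divides the class by the Jacobian
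determinant at $u$.
\item[(R2)] On $\C^d\smallsetminus\{0\}$, the Dolbeault class of $\beta$ is, up
to sign, the class of the \v{C}ech cocycle $1/v_1\cdots v_d$ for the covering
by the sets $\{v_j\neq0\}$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:generating}]
\emph{Step 1: the class of $\eta$.} For $V\subset X$ open, let $\cE^n(V)$ be
the space of $n$-forms on $V\times Y$. As $Y\cong\R^{d-1}$, the Poincar\'e
lemma shows that restriction to $y=\one$ is a homotopy equivalence from
$\cE^\bullet$ to the Dolbeault complex. Hence $\cE^\bullet$ is an equivariant
resolution of $\cO_X$, and $\eta$ defines a class
$[\eta]\in H^{d-1}_\Gamma(X^\circ)$. Its image in $H^{d-1}(X^\circ,\cO)$ is the
Dolbeault class of $\eta|_{y=\one}$.

\emph{Step 2: the class is algebraic up to a constant.} By (E1) and the
vanishing of local cohomology below degree $d$, the localization sequences give
a commutative diagram with exact rows
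\[
\begin{CD}
 H^{d-1}_\Gamma(A)@>>>H^{d-1}_\Gamma(U)@>{\res}>>H^d_Z(A,\cO)^\Gamma
 @>>>H^d_\Gamma(A)\\
 @VVV @VVV @VVV @VVV\\
 H^{d-1}_\Gamma(X)@>>>H^{d-1}_\Gamma(X^\circ)@>{\res}>>H^d_Z(X,\cO)^\Gamma
 @>>>H^d_\Gamma(X).
\end{CD}
\]
By GAGA \cite{Se} we have $H^j(A,\cO)\otimes_{\Qbar}\C=H^j(X,\cO)$. With (E1)
and (E2) this gives $H^d_\Gamma(A)\otimes_{\Qbar}\C=H^d_\Gamma(X)$, so the last
vertical map is injective.

For each $u\in Z$ choose parameters $\pi_{u,j}\in\cO_{A,u}$ with
$\dd\pi_{u,j}=\omega_j$ at $u$, and put
\[
 \varrho:=\sum_{u\in Z}\epsilon(u)\,[1/\pi_{u,1}\cdots\pi_{u,d}]\in H^d_Z(A,\cO).
\]
This element is $\Gamma$-invariant by (R1), since $\gamma^{\one}=1$. The smooth
remainder in Lemma \ref{lem:singularity} is $\bar\partial$-closed by
continuity, so it has no residue. By (R2), the residue of $[\eta]$ is
$\pm\sum_u\epsilon(u)[1/\prod_j(v_j-u_j)]$. By (R1), the residue of
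$\Omega^{-\one}[\eta]$ is then the image of $\pm\varrho$. It follows that
$\varrho$ maps to zero in $H^d_\Gamma(X)$, hence in $H^d_\Gamma(A)$. So there
is a class $\theta\in H^{d-1}_\Gamma(U)$ whose analytification $\theta^\an$ has
the same residue as $\Omega^{-\one}[\eta]$.

The difference $\theta^\an-\Omega^{-\one}[\eta]$ comes from
$H^{d-1}_\Gamma(X)$. Now $H^j(X,\cO)$ has the basis
$\bigwedge_{l\in J}\dd\bar v_l$ with $\#J=j$. For $0<j<d$ the group $\Gamma$
acts on each basis vector by a non-trivial character, by Lemma \ref{lem:units}.
So $H^{d-1}_\Gamma(X)=H^{d-1}(\Gamma,H^0(X,\cO))$, and the germs of the
difference are represented by a constant function.

\emph{Step 3: integral germs.} The scheme $\cU$ is quasi-compact and separated,
and $\Qbar=R[1/p]$. Thus $H^j(U,\cO)=H^j(\cU,\cO)[1/p]$, and by (E1) and (E2)
also $H^{d-1}_\Gamma(U)=H^{d-1}_\Gamma(\cU)[1/p]$. Choose $n_0$ and a lift
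$\widetilde\theta\in H^{d-1}_\Gamma(\cU)$ of $p^{n_0}\theta$. We define
$(p^{n_0}f_Q)_Q\in\prod_Q\cO_{\cA,Q}$ to be any representative of
$\widetilde\theta|_{\cU(\Fbar)}$.

Let $\phi$ be admissible with support $\Delta$, and let $\ell:=\ell_{\phi,k}$.
By (E3), the family $(f_{\bar x})_{x\in\Delta}$ represents
$\theta^\an|_\Delta$. Since $\ell$ factors through the coinvariants and kills
constants, Step 2 gives
\[
 \ell\bigl((f_{\bar x})_x\bigr)=\ell(\theta^\an|_\Delta)
 =\Omega^{-\one}\ell([\eta]|_\Delta)
 =\Omega^{-\one}\int_{Y/\Gamma}\ell(\eta).
\]
The last equality holds because $\ell$ is an equivariant map from the
resolution $\prod_{x\in\Delta}\cE_x^\bullet$ of $\prod_{x\in\Delta}\cO_{X,x}$
to the de Rham complex of $Y$, which resolves $\C$. Proposition
\ref{prop:hecke} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection*{Construction of $L_p$}
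Let $\nu:=N\frf$, and let $\frb$ run through integral ideals prime to $p\frf$
which represent the ray classes modulo $\frf$. The finite set
\[
 \Delta_\frb:=\nu^{-1}(1+\frf\frb^{-1})/\cO_L\subset L/\cO_L
\]
is $\Gamma$-stable and consists of points of order prime to $p$. It does not
contain $0$, because $\frf\neq\cO_L$. For $t\in G_\tors$ we can therefore
define
\[
 F_{\frb,t}:=\sum_{x\in\Delta_\frb}f_{\overline{x+t}}\,(x+t+\,\cdot\,)
 \in p^{-n_0}B ,
\]
where each term is the Taylor series at $x+t$ of a function from Theorem
\ref{thm:generating}. A point $u\in G^0_\tors$ reduces to $0$, so
$F_{\frb,t+u}=\tau_uF_{\frb,t}$. Let $\mu_\frb$ be the distribution on
$T=\cO_p$ which Theorem \ref{thm:moments} attaches to this family.

For an affinoid algebra $S$ and $\kappa\in\widehat\cG_{W(\Sigma)}(S)$ we put
\begin{equation}\label{eq:Lp}
 L_p(\kappa):=\frac{\Omega_p^{\one}}{[\cO_\frf^\times:\Gamma]}
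 \sum_\frb\kappa([\frb])\int_{\cO_p^\times}
 \kappa\bigl(\rec(z/\nu)\bigr)\,z^{-\one}\,\dd\mu_\frb\ \in S .
\end{equation}
To see that this is defined, let $H$ be the integrand, extended by zero. By
\eqref{eq:weights}, for large $m$ and $a\in\cO_p^\times$ we have
\[
 H(z)=H(a)\exp\Bigl(\sum_j(s_{\sigma_j}-1)\log\bigl(1+(z_j-a_j)/a_j\bigr)\Bigr)
 \qquad\text{on }a+p^m\cO_p .
\]
So $H\in C_m(S)$ for large $m$. The element \eqref{eq:Lp} is functorial in $S$.
It therefore defines a rigid analytic function on $\widehat\cG_{W(\Sigma)}$.

\subsection*{The value at $\chi$}
By Lemma \ref{lem:units} we have $\alpha=\uk$. Put
$\rho:=\prod_{\frp\mid p}\rho_\frp$. By \eqref{eq:avatar}, the integrand for
$\kappa=\chi$ is $\nu^{-dk}\rho(z/\nu)z^{\uk-\one}$. The Fourier transform of
$\rho(z/\nu)$ is $\widehat\rho(\nu t)$. Define $\phi_\frb$ on $L/\cO_L$ by
\[
 \phi_\frb(x+t):=\widehat\rho(\nu t)\qquad(x\in\Delta_\frb,\ t\in G_\tors),
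\]
and by zero elsewhere. This function is admissible: it is $\Gamma$-invariant
because $\chi_p(\Gamma)=1$, and its sums over cosets of $Z$ vanish because
$\rho$ vanishes on $p\cO_p$. By \eqref{eq:integration} and Theorem
\ref{thm:generating}, the integral in \eqref{eq:Lp} equals
\[
 \nu^{-dk}\,\Omega_p^{\uk-\one}\,(\uk-\one)!\;\Omega^{-\uk}E_k(\phi_\frb,0).
\]
Let $M_\frb:=1+\frf\frb^{-1}[1/p]\subset L^\times$. As
$[\frf\frb^{-1}:\nu\cO_L]$ is prime to $p$, the preimage of
$\Delta_\frb+G_\tors$ in $L$ is $\nu^{-1}M_\frb$. For $\lambda\in M_\frb$ we
have $\phi_\frb(\lambda/\nu)=\widehat\rho(\lambda)$. Substituting $\lambda/\nu$
for $\lambda$ in the Eisenstein series, we arrive at
\begin{equation}\label{eq:value}
 \frac{L_p(\chi)}{\Omega_p^\alpha}=(\alpha-\one)!\,\frac{D(0)}{\Omega^\alpha},
 \qquad
 D(s):=\frac1{[\cO_\frf^\times:\Gamma]}\sum_\frb\sum_{\lambda\in M_\frb/\Gamma}
 \frac{\chi(\frb)\,\widehat\rho(\lambda)}{\lambda^\alpha\,N(\lambda\frb)^s}.
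\end{equation}
Here $D(s)$ is continued analytically by Proposition \ref{prop:hecke}.

\subsection*{The Euler factors}
The map $(\frb,\lambda)\mapsto\lambda\frb$ sends the index set of $D(s)$ onto
the set of fractional ideals which are prime to $\frf$ and integral outside
$p$. Each fiber has $[\cO_\frf^\times:\Gamma]$ elements. Write
$\lambda\frb=\fra\prod_{\frp\mid p}\frp^{n_\frp}$ with $\fra$ integral and
prime to $p\frf$. Then \eqref{eq:product} gives
\[
 \chi(\frb)\lambda^{-\alpha}\widehat\rho(\lambda)
 =\chi(\fra)\prod_{\frp\mid p}(\chi_\frp\widehat\rho_\frp)(\lambda).
\]
We have $\widehat\rho_\frp(a\lambda)=\chi_\frp(a)^{-1}\widehat\rho_\frp(\lambda)$
for local units $a$. So the factor at $\frp$ depends only on the valuation
$n_\frp$ of $\lambda$, and we denote it by $g_\frp(n_\frp)$. For
$\operatorname{Re}s>1$ we obtain
\[
 D(s)=L_{p\frf}(\chi,s)\prod_{\frp\mid p}D_\frp(s),\qquad
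 D_\frp(s):=\sum_{n\in\Z}g_\frp(n)N\frp^{-ns}.
\]

If $m_\frp=0$, then $\rho_\frp$ is the characteristic function of
$\cO_{L,\frp}^\times$. Hence
$\widehat\rho_\frp=\mathbf{1}_{\cO_{L,\frp}}
-N\frp^{-1}\mathbf{1}_{\frp^{-1}\cO_{L,\frp}}$, and summing two geometric
series gives
\[
 D_\frp(s)=\frac{1-\chi(\frp^{-1})N\frp^{s-1}}{1-\chi(\frp)N\frp^{-s}} .
\]
The denominators turn $L_{p\frf}(\chi,s)$ into $L_\frf(\chi,s)$. If
$m_\frp>0$, then $\widehat\rho_\frp(\lambda)$ is a Gauss sum of a character of
conductor $\frp^{m_\frp}$. It vanishes unless $\lambda$ has valuation
$-m_\frp$, which is the valuation of $c^{-1}$. Thus
$D_\frp(s)=(\chi_\frp\widehat\rho_\frp)(c^{-1})N\frp^{m_\frp s}$. Continuing to
$s=0$ and using \eqref{eq:local}, we find
\[
 D(0)=\Local(\chi,\Sigma)
 \prod_{\frp\mid p}\Bigl(1-\frac{\chi(\frp^{-1})}{N\frp}\Bigr)L_\frf(\chi,0).
\]
Together with \eqref{eq:value} this proves Theorem \ref{thm:main}. \qed

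\end{document}
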